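\documentclass[11pt,twoside]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\ep}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{\Large\bf Scalar conservation laws with rough (stochastic) fluxes:\\ causality implies the entropy condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that, for scalar conservation laws with fluxes driven by fractional Brownian motion, the entropy condition is a consequence of non-anticipation. If a bounded solution satisfies the kinetic formulation with a defect measure of arbitrary sign and is adapted to the noise, then the measure is nonnegative. This holds in every dimension, for every Hurst index and for arbitrarily small noise. The components of the flux need not be convex or related to each other. It follows that the pathwise entropy solution of Lions, Perthame and Souganidis is the only adapted solution with finite entropy production, a statement which is false without noise. The proof uses no It\^o calculus. It is based on a two-point identity for the kinetic function, tested against the conditional law of the future of the path and averaged over many scales.
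\end{abstract}

{\bf Key words.} Rough fluxes, kinetic formulation, quasi-solutions, well-posedness by noise.

{\bf AMS Class. Numbers.} 35L65; 35R60; 60G22; 60H15

\section{Introduction}

We show that a rough random flux selects the entropy solution of a scalar conservation law among all non-anticipating solutions with finite entropy production.

Consider a flux
\begin{equation}\label{flux}
A=(A_1,\dots,A_N)\in C^3(\R;\R^N),
\end{equation}
which is nonlinear in the sense that
\begin{equation}\label{nd}
\Sigma=\{\xi\in\R:\ A_1''(\xi)\cdots A_N''(\xi)=0\}\quad\text{has Lebesgue measure zero},
\end{equation}
a continuous path $W=(W^1,\dots,W^N)$ with $W_0=0$, and the equation
\begin{equation}\label{scl}
du+\sum_{i=1}^N (A_i(u))_{x_i}\circ dW^i=0\quad\text{in}\quad\R^N\times(0,T).
\end{equation}
For analytic fluxes, \eqref{nd} only says that no component is affine.

Lions, Perthame and Souganidis \cite{LPS} gave a meaning to \eqref{scl} and proved that it is well posed. Their definition has two parts. The first is the kinetic equation of \cite{LPT}, with a defect measure $m$ on its right hand side, tested along the characteristics. The second is the entropy condition $m\ge0$, which is what yields uniqueness.

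Solutions for which $m$ is only a signed measure are called quasi-solutions, or solutions with finite entropy production. When $W_t=(t,\dots,t)$ they form a large class, which contains all weak solutions of bounded variation and, hence, rarefaction shocks and the nonclassical shocks of \cite{LeF}. They share some of the structure of entropy solutions (see \cite{DOW,DW,LO,Mar}), but they are not determined by their initial data.

It is a basic question whether noise can take over the role of the entropy condition. Linear transport noise restores uniqueness for linear equations \cite{FGP}, but for spatially homogeneous conservation laws it is only a translation; see Flandoli \cite{Fl}. Gess and Maurelli \cite{GM} used it to obtain uniqueness for fluxes that are irregular in space, within the class of entropy solutions. The works closest to ours are those of Gess and Souganidis \cite{GS} and Chouk and Gess \cite{CG}. They introduced the quasi-solutions of \eqref{scl} and showed that Brownian and, respectively, fractional Brownian paths improve their Sobolev regularity. To our knowledge, neither the uniqueness of these solutions nor the sign of their defect measure has been obtained before.

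Here we take
\begin{equation}\label{path}
W=\beta+\sigma Z,\qquad \sigma>0,\qquad \beta\in C^{0,H}([0,T];\R^N)\ \text{ deterministic},
\end{equation}
where $Z$ is an $N$-dimensional fractional Brownian motion with Hurst index $H\in(0,1)$. This includes Brownian motion, and it includes arbitrarily small perturbations of the classical equation or of any H\"older path. Our result, Theorem \ref{main}, is that \emph{every adapted quasi-solution of \eqref{scl} has $m\ge0$}. The equation and the class of quasi-solutions are invariant under time reversal. The direction in which entropy decreases is therefore fixed by the filtration alone.

The following picture, which is not used in the proofs, explains why. To maintain a jump which the motion of the path should open into a fan, one has to pay in entropy each time the path turns back. A rough path turns back at all scales, so the total is finite only if the jump is maintained at times after which the path stays on one side. Such times exist, but they cannot be recognized from the past. For fractional Brownian motion this is the two-way crossing theorem of Peyre \cite{Pe}.

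There are three difficulties in making this into a proof. First, $m$ is not known to be concentrated on shocks. Second, it may live on exceptional times, at which the past strongly biases the future of the path. Third, $W$ is in general neither a semimartingale nor a Markov process. In particular the $H^{-1}$ estimate for the It\^o form, which suggests itself when $N=1$ and $H=1/2$ by analogy with the porous medium equation, is not available.

We work instead with pairs consisting of a point above the graph of $u$ and a higher point below it. Two such points cannot have the same position $x$. Every pair that the noise is about to bring together must therefore be removed by $m$, and this gives an identity with a sign. The identity is related to the interaction identity of Varadhan, as used by Golse and Perthame \cite{GP}, to Brenier's transport-collapse scheme \cite{Br}, and to the non-crossing property in Marconi \cite{Mar}. The new points are to test with the conditional law of the future increments and to average over a growing number of scales. For pairs at distinct levels, the identity shows that at each point of space-time the negative part of $m$ is at most an atom in the kinetic variable. For pairs at nearby levels, combined with a Lipschitz approximation and the relative entropy of Dafermos \cite{Da} and DiPerna \cite{Di}, it excludes that atom.

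The kinetic formulation is recalled in Section \ref{sec:kf} and the results are stated in Section \ref{sec:res}. Section \ref{sec:paths} contains the estimates on the noise, Section \ref{sec:two} the two-point identity, and Section \ref{sec:proof} the proof of the main theorem. In Section \ref{sec:ex} we show that the noise, the adaptedness and the finiteness of $m$ are all needed.

\section{Review of the kinetic formulation}\label{sec:kf}

In this section $W$ is any continuous path. We write $a=A'$. Products and quotients of vectors, like $a(\xi)w$ and $b^{-1}z$, are taken componentwise, $\det b=b_1\cdots b_N$, and $\cB(x,r)$ is a ball in $\R^N$. Let
\[
f(x,\xi,t)=\one_{\{\xi<u(x,t)\}}\quad\text{and}\quad\bar f=1-f .
\]
For smooth paths the kinetic equation is $f_t+a(\xi)\dot W\cdot D_xf=m_\xi$. Test functions which are constant along its characteristics remove the derivative of the path and lead to the following notion (see \cite{LPS,GS,CG}).

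\begin{definition}\label{def}
A bounded $u\in C([0,T];L^1_{\rm loc}(\R^N))$ is a quasi-solution of \eqref{scl} if there is a signed measure $m$ on $\R^N\times\R\times(0,T]$, finite on bounded sets and vanishing for large $|\xi|$, such that, for all $\Phi\in C^1_c(\R^{N+1})$ and $0\le t_0\le t_1\le T$,
\begin{equation}\label{K}
\Big[\int\Phi(x-a(\xi)W_r,\xi)f(x,\xi,r)\,dx\,d\xi\Big]_{r=t_0}^{r=t_1}
=-\int_{(t_0,t_1]}\partial_\xi\big[\Phi(x-a(\xi)W_r,\xi)\big]\,dm(x,\xi,r).
\end{equation}
It is a pathwise entropy solution if $m\ge0$.
\end{definition}

The condition for large $|\xi|$ says that the equation has no source term. It is automatic if $m$ has finite mass on $\R^N\times\R\times(0,T]$ or, for periodic solutions, over a period, because $m_\xi=0$ outside the range of $u$. The function $\chi=f-\one_{\{\xi<0\}}$ used in \cite{LPS} satisfies the same identity as $f$.

The well-posedness result of \cite[Theorem 3.2]{LPS} reads as follows. It is needed only for Corollary \ref{cor}.

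\begin{theorem}\label{LPSthm}
Assume \eqref{flux} and $u^0\in(L^1\cap L^\infty)(\R^N)$. There is exactly one pathwise entropy solution $u\in C([0,T];L^1(\R^N))$ with $u(\cdot,0)=u^0$ and with $m$ of finite mass. The map $u^0\mapsto u(\cdot,t)$ is an $L^1$-contraction, and $u$ depends continuously on $W\in C([0,T];\R^N)$.
\end{theorem}

We collect next the consequences of \eqref{K} that do not involve the sign of $m$.

\begin{proposition}\label{basic}
Assume \eqref{flux} and \eqref{nd}, and let $u$ be a quasi-solution.

(i) The measure $|m|$ charges neither a single time nor the set $\{\xi\in\Sigma\}$.

(ii) The restriction of $m$ to $(0,t]$ is a measurable function of $u$ and $W$ on $[0,t]$. If $|u|\le U$ on $[0,t]$, it vanishes for $|\xi|>U$.

(iii) If $\Phi\in C^1_c(\R^{2N+2})$ and $\Phi_r=\Phi(x-a(\xi)W_r,\xi,y-a(\zeta)W_r,\zeta)$, then
\begin{equation}\label{K2}
\begin{aligned}
\Big[\int\Phi_r\,\bar f(x,\xi,r)f(y,\zeta,r)\,dx\,d\xi\,dy\,d\zeta\Big]_{r=t_0}^{r=t_1}
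={}&\int_{(t_0,t_1]}\Big(\int\partial_\xi\Phi_r\,f(y,\zeta,r)\,dy\,d\zeta\Big)dm(x,\xi,r)\\
&-\int_{(t_0,t_1]}\Big(\int\partial_\zeta\Phi_r\,\bar f(x,\xi,r)\,dx\,d\xi\Big)dm(y,\zeta,r).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Letting $t_0\uparrow t_1$ in \eqref{K} shows that the part of $m$ at time $t_1$ has zero $\xi$-derivative. It vanishes for large $|\xi|$, hence everywhere.

Next take $\Phi=\varphi(x)\theta_j(\xi)$, cut off outside the $\xi$-support of $m$. Here $\theta_j$ is the primitive, vanishing at $-\infty$, of $\theta\chi_j$, where $\theta\in C_c(\R)$ and the continuous functions $\chi_j$ decrease to the indicator of the closed set $\Sigma$. By \eqref{nd}, $\theta_j\to0$ uniformly. Thus
\[
\int_{(t_0,t_1]}\varphi(x-a(\xi)W_r)\,\theta(\xi)\one_\Sigma(\xi)\,dm=0
\]
for all $\varphi,\theta,t_0,t_1$, which proves (i).

For (ii), let $\phi\in C_c^1(\R^{N+1})$ and apply \eqref{K} on each interval $(r_j,r_{j+1}]$ of a partition with $\Phi=\phi(x+a(\xi)W_{r_j},\xi)$. As the mesh tends to zero, the sum of the right hand sides tends to $-\int\phi_\xi\,dm$. This determines $m_\xi$, and so $m$, and shows that $m_\xi=0$ for $|\xi|>U$.

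When $\Phi$ is a tensor product, \eqref{K2} is the product rule for continuous functions of bounded variation. The general case follows by density.
\end{proof}

\section{Adapted quasi-solutions}\label{sec:res}

Let $(\Omega,(\cF_t)_{t\in\R},P)$ be a filtered probability space satisfying the usual conditions. Let $B$ be a two-sided $N$-dimensional Brownian motion whose increments $B_t-B_s$ are $\cF_t$-measurable and independent of $\cF_s$. The process in \eqref{path} is, up to normalization, given by the Mandelbrot--Van Ness formula
\begin{equation}\label{Z}
Z_t=\int_{-\infty}^{\infty}\big[(t-r)_+^{H-1/2}-(-r)_+^{H-1/2}\big]\,dB_r .
\end{equation}
After an integration by parts, $Z$ is a Borel function of the path $B$. The filtration may be larger than the one generated by the noise.

\begin{definition}
A process $u$ is an adapted quasi-solution of \eqref{scl} if it is almost surely a quasi-solution and $u(\cdot,t)$ is $\cF_t$-measurable for every $t\in[0,T]$.
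\end{definition}

No moment of $u$ or $m$ is required. By Proposition \ref{basic}, the measure $m$ is adapted as well.

Our main theorem is:

\begin{theorem}\label{main}
Assume \eqref{flux}, \eqref{nd} and \eqref{path}, with any $H\in(0,1)$. If $u$ is an adapted quasi-solution of \eqref{scl}, then $m\ge0$ almost surely, that is, $u$ is a pathwise entropy solution.
\end{theorem}

The solution of Theorem \ref{LPSthm} is adapted, since at time $t$ it is a continuous function of the path on $[0,t]$. The two theorems together therefore give:

\begin{corollary}\label{cor}
Assume \eqref{flux}, \eqref{nd}, \eqref{path} and $u^0\in(L^1\cap L^\infty)(\R^N)$. There is exactly one adapted quasi-solution with initial datum $u^0$, paths in $C([0,T];L^1(\R^N))$ and $|m|$ of finite mass. It is a continuous function of $W$, and any two such solutions satisfy the $L^1$-contraction. If $\beta_t=(t,\dots,t)$, then, as $\sigma\to0$, it converges almost surely in $C([0,T];L^1(\R^N))$ to the Kruzhkov solution of $u_t+\operatorname{div}A(u)=0$.
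\end{corollary}

Theorem \ref{main} is local, so it covers the periodic quasi-solutions of \cite{CG} as soon as they are adapted. These inherit all the properties of entropy solutions. For the Burgers equation with Brownian path, for example, they are almost surely Lipschitz continuous at each fixed positive time by Gassiat and Gess \cite{GG}, whereas the averaging estimates of \cite{GS,CG} give less than half a derivative. The non-entropic example in \cite[Section 6]{GS} is built from entropy super-solutions, that is, with a source term, and so does not fall under Definition \ref{def}.

Replacing $A$ by $\sigma A$ and $\beta$ by $\beta/\sigma$, we assume from now on that $\sigma=1$. We extend $\beta$ by constants outside $[0,T]$.

\section{Estimates for the paths}\label{sec:paths}

For $k\ge0$ let $h_k=2^{-k}$ and $\ell_k=h_k^H$. A \emph{window} of generation $k$ is an interval
\[
J=[t_J-h_k,\,t_J+3h_k]\quad\text{with}\quad t_J\in h_k\mathbb Z .
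\]
When $J$ is given we drop the index $k$, and we set $J^0=(t_J-h,t_J]$ and $J'=[t_J+2h,t_J+3h]$.

Fix an even integer $\nu$ so large that $\delta=2/\nu$ satisfies $\delta<H$ and $(N+2)\delta\le1/2$. The size of the noise on $J$ is measured by the seminorm
\[
X_J=\Big(\frac1{|J|^2}\iint_{J\times J}\Big[\frac{|Z_{s'}-Z_s|^\nu}{|s'-s|^{\nu H}}+\frac{|B_{s'}-B_s|^\nu}{|s'-s|^{\nu/2}}\Big]ds\,ds'\Big)^{1/\nu}.
\]
The Garsia--Rodemich--Rumsey inequality gives, for $r,s\in J$,
\begin{equation}\label{GRR}
|W_s-W_r|\le C(1+X_J)\,\ell\,\big(|s-r|/h\big)^{H-\delta}\quad\text{and}\quad|B_s-B_r|\le CX_Jh^{1/2}.
\end{equation}
For $\eta\in L^2(\R;\R^N)$ we write $X_J(\eta)$ for the value of $X_J$ when $dB$ is replaced by $\eta\,dr$.

The first estimate says that at \emph{every} time, however exceptional, most scales are typical. A uniform control of the number of atypical scales also underlies \cite{Pe}.

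\begin{lemma}\label{scales}
There is $M_0\ge1$ such that $P(\Omega_n)\to1$, where $\Omega_n$ is the event that, for all $t\in[0,T]$, the sum of $X_J$ over the windows $J\ni t$ of generations $n<k\le2n$ is at most $M_0n$.
\end{lemma}

\begin{proof}
Both difference quotients in $X_J$ are Wiener integrals of scalar kernels $\mathsf k_{s,s'}$ with
\[
\|\mathsf k_{s,s'}\|_{L^2}\le C\quad\text{and}\quad\mathsf k_{s,s'}(r)=\mathsf k_{0,s'-s}(r-s).
\]
Hence $\E X_J\le C$ and $X_J(\eta)\le C\|\eta\|_{L^2}$.

Suppose that $\eta$ is supported in a set $S$. By the translation property, the mean of $\|\mathsf k_{s,s'}\|^2_{L^2(S)}$ over $J\times J$ is at most $C|S|/h$. Thus $X_J(\eta)\le C(|S|/h)^{1/\nu}\|\eta\|_{L^2}$. Also $|\mathsf k_{s,s'}(r)|\le Ch^{1-H}\operatorname{dist}(r,J)^{H-3/2}$ when $\operatorname{dist}(r,J)\ge h$. Thus $X_J(\eta)\le C(h/\operatorname{dist}(S,J))^{1-H}\|\eta\|_{L^2}$ when $\operatorname{dist}(S,J)\ge h$.

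Fix $t$, let $Y$ be the sum in the statement, and let $\eta_i$, $i\in\mathbb Z$, be the restriction of $\eta$ to $\{2^{-i-1}<|r-t|\le2^{-i}\}$. With $\epsilon=\min(1/\nu,1-H)$, the bounds above give
\[
Y(\eta)\le C\sum_{n<k\le2n}\sum_i2^{-\epsilon|i-k|}\|\eta_i\|_{L^2}\le C\sqrt n\,\|\eta\|_{L^2}.
\]
So $Y$ is the supremum of countably many centered Gaussian variables of variance at most $Cn$, and $\E Y\le Cn$. The Gaussian concentration inequality \cite[Theorem 7.1]{Le} yields $P(Y>M_0n)\le8^{-n}$ if $M_0$ is large. As $t$ varies there are at most $C4^n$ different sums $Y$, and the claim follows.
\end{proof}

For a Borel function $Y$ of the path $B$ and $r\ge0$, let $\E_rY$ be its average when $B$ is kept up to time $r$ and the later increments are replaced by those of an independent Brownian motion. This is a predictable version of $\E[Y|\cF_r]$. If $m$ is an adapted measure which charges no single time and has bounded total mass, then
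\begin{equation}\label{proj}
\E\int Y\,dm(x,\xi,r)=\E\int\E_rY\,dm(x,\xi,r).
\end{equation}
Here the bounded function $Y$ may depend in addition on $(x,\xi)$ and, predictably, on $(\omega,r)$. Indeed, suppose that $Y$ is a predictable function times a continuous function of $B_{r+\cdot}-B_r$. Then \eqref{proj} follows by freezing the second factor at the right endpoints of a fine partition and using independence. A monotone class argument gives the general case. It is through \eqref{proj} that causality acts on $m$.

The second estimate describes the conditional law of the future increments, after atypical paths have been discarded.

\begin{lemma}\label{kernel}
Let $M,L\ge1$. For every window $J$ with $t_J\ge0$ there are a random variable $G_J\in[0,1]$ and a function $\kappa^J_r(w)\ge0$ with the following properties. The function $\kappa^J$ is predictable, vanishes unless $t_J\le r\le t_J+3h$, and is of class $C^2$ in $w\ne0$. For bounded $\Psi$ and such $r$,
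\begin{equation}\label{law}
\E_r\Big[\frac1h\int_{J'\cap(r,\infty)}G_J\,\Psi(W_s-W_r)\,ds\Big]=\int\Psi(w)\kappa_r^J(w)\,dw .
\end{equation}
Moreover, with constants independent of $J$,
\begin{align}
|w|^{N+i}|D^i\kappa^J_r(w)|&\le C(|w|/\ell)^{1/2}\one_{\{|w|\le C\ell\}}&&\text{for }i=0,1,2,\label{up}\\
\kappa^J_r(w)&\ge c\,\ell^{-N}\,\E_r\one_{\{X_J\le M\}}&&\text{for }|w|\le L\ell,\ \ t_J\le r\le t_J+h.\label{low}
\end{align}
Finally, $\operatorname{osc}_JW\le C\ell$ where $G_J\ne0$, and $|W_r-W_{t_J}|\le C\ell$ where $\kappa^J_r\ne0$.
\end{lemma}

\begin{proof}
Let $G_J=\chi((X_J/M')^\nu)$, where $0\le\chi\le1$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and $M'$ is chosen below. For $t_J\le r<s$ in $J$ let
\[
\Delta=\frac{B_s-B_r}{\sqrt{s-r}},\qquad\ell_{r,s}=\frac{(s-r)^H}{H+1/2},\qquad dB^y=dB+(y-\Delta)\frac{\one_{[r,s]}}{\sqrt{s-r}}\,dt .
\]
Thus $B^y$ is the path in which $\Delta$ has been replaced by $y\in\R^N$. The vector $\Delta$ has the standard Gaussian density $\gamma$ and is independent of $\cF_r$ and of the paths $B^y$. By \eqref{Z}, passing from $B$ to $B^y$ adds $\ell_{r,s}(y-\Delta)$ to $W_s-W_r$. It follows that $\E_r[G_J\Psi(W_s-W_r)]=\int\Psi\,\kappa_{r,s}\,dw$, where
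\[
\kappa_{r,s}(w)=\ell_{r,s}^{-N}\,\E_r\big[\gamma(y)\,G_J(B^y)\big]\quad\text{with}\quad y=\Delta+\frac{w-(W_s-W_r)}{\ell_{r,s}} .
\]
We obtain \eqref{law} with $\kappa^J_r=h^{-1}\int_{J'\cap(r,\infty)}\kappa_{r,s}\,ds$.

Since $X_J(\eta)\le C\|\eta\|_{L^2}$, the first two derivatives of the polynomial $y\mapsto X_J(B^y)^\nu$ are bounded by $C(1+X_J(B^y))^\nu$. Hence $|D^i\kappa_{r,s}|\le C\ell_{r,s}^{-N-i}$ for $i\le2$. Write $\vartheta=(s-r)/h$. By \eqref{GRR}, $\kappa_{r,s}$ is supported in $|w|\le C\ell\vartheta^{H-\delta}$. Therefore
\[
|w|^{N+i}|D^i\kappa_{r,s}(w)|\le C\Big(\frac{|w|}{\ell\vartheta^{H-\delta}}\Big)^{1/2}\vartheta^{-(N+2)\delta}\,\one_{\{|w|\le C\ell\}} .
\]
The right hand side is integrable over $0<\vartheta\le3$ by the choice of $\delta$, and \eqref{up} follows. The last assertions of the lemma also follow from \eqref{GRR}.

If $s-r\ge h$, $|w|\le L\ell$ and $X_J\le M$, then \eqref{GRR} gives $|\Delta|+|y|\le C(M+L)$. Consequently $X_J(B^y)\le M+C|y-\Delta|\le M'$ for a suitable $M'=M'(M,L)$. In this case $\gamma(y)G_J(B^y)\ge c$, which proves \eqref{low}.
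\end{proof}

\section{A two-point identity}\label{sec:two}

Let $u$ be an adapted quasi-solution. We fix $R,U>0$, write $\cB_R=\cB(0,R)$ and consider the stopping time
\[
\tau=T\wedge\inf\big\{t:\ \|u(\cdot,t)\|_\infty+|m|(\cB_R\times\R\times(0,t])>U\big\}.
\]
Almost surely $\tau=T$ for large $U$. It is thus enough to study the restriction of $m$ to $\cB_R\times\R\times(0,\tau]$, which we still call $m$. Its total mass is at most $U$. If $\tau>0$, then $|u|\le U$ on $[0,\tau]$ by lower semicontinuity.

We equip the set of points $e=(\omega,t,x)\in\Omega\times(0,T]\times\cB_R$ with the product of the predictable and the Borel $\sigma$-fields. On functions of $(e,\xi)$ we define the measure $\bm$ by $\int\cdot\;d\bm=\E\int\cdot\;dm$, and we disintegrate it as
\[
d\bm=\mu_e(d\xi)\,\lambda(de),
\]
where $\lambda$ is the marginal of $|\bm|$. The $\mu_e$ are signed measures on $[-U,U]$ of total variation one.

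This operation respects positive and negative parts. Indeed, let $S$ be a positive set for $\bm$ and let $\varphi(x,\xi)\ge0$ be bounded. Then $\int_{(0,t]}\varphi\one_S\,dm$ is a continuous submartingale of finite variation, hence nondecreasing, and so $\one_Sm\ge0$ almost surely. The same argument applies to negative sets. Thus $\E\int\cdot\;dm^\pm=\int\cdot\;\mu_e^\pm(d\xi)\lambda(de)$, and we have to show that $\mu_e^-=0$ for $\lambda$-almost every $e$.

We localize with the weights
\begin{equation}\label{weights}
\phi(e)=\one_F(\omega)\one_{(t',t'']}(t)\varphi(x),\qquad t'<t''\text{ dyadic},\quad F\in\cF_{t'},\quad0\le\varphi\in C^1_c(\cB_R).
\end{equation}
An integrable function of $e$ whose integral against every such $\phi$ is nonnegative is itself nonnegative $\lambda$-almost everywhere.

Given $\phi$, $M$ and $L$, let $\cJ_n$ be the set of windows of generations $n<k\le2n$ with $t'\le t_J<t''$, and let $\kappa^n_t=n^{-1}\sum_{J\in\cJ_n}\kappa^J_t$. Summing \eqref{up} gives, for $i=0,1,2$,
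\begin{equation}\label{upn}
|w|^{N+i}|D^i\kappa^n_t(w)|\le\frac Cn\min\big(1,(|w|/\ell_{2n})^{1/2}\big)\one_{\{|w|\le C\ell_n\}} .
\end{equation}
The relative velocity of two levels is $b=b(\xi,\zeta)=a(\xi)-a(\zeta)$, and we consider the open set
\[
\cO=\{(\xi,\zeta):\ \xi<\zeta,\ \det b\ne0\}.
\]
By \eqref{nd} the level sets of each $a_i$ are null. Hence $\cO$ meets every horizontal and every vertical half-line of $\{\xi<\zeta\}$ in a set of full measure.

For $(\xi,\zeta)\in\cO$ let $K_n(z,\xi,\zeta)=\kappa^n_t(b^{-1}z)/|\det b|$. If $\partial$ is a derivative in $(\xi,\zeta)$, then
\begin{equation}\label{dK}
\partial K_n=-\frac1{|\det b|}\sum_{i=1}^N\frac{\partial b_i}{b_i}\,\big[\partial_{w_i}(w_i\kappa^n_t)\big](b^{-1}z).
\end{equation}
For each $e$ we define on $\cO$ the averages
\[
p_n(\xi,\zeta)=\int K_n(z,\xi,\zeta)f(x+z,\zeta,t)\,dz\quad\text{and}\quad q_n(\xi,\zeta)=\int K_n(z,\xi,\zeta)\bar f(x-z,\xi,t)\,dz .
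\]
For $\psi\in C_c^1(\cO)$, and with $\partial_1,\partial_2$ the derivatives in the two arguments, we set
\[
\Theta[\psi,p,q](\xi)=\int\big[\partial_2(\psi q)(\zeta,\xi)-\partial_1(\psi p)(\xi,\zeta)\big]\,d\zeta .
\]
Finally, the pairs which at time $t_J$ are on a collision course are counted by
\[
Q_J=\int\varphi(x)\,\psi(\xi,\zeta)\,\kappa^J_{t_J}(w)\,\bar f(x,\xi,t_J)\,f(x+bw,\zeta,t_J)\,dw\,dx\,d\xi\,d\zeta .
\]

The identity is:

\begin{proposition}\label{two}
Let $\psi_n\in C^1_c(\cO)$ take values in $[0,1]$ and have supports in a fixed bounded set. Assume that the integral of $|D\psi_n|+\psi_n\sum_i|b_i|^{-1}$ in either variable is at most $Cn$, uniformly in the other. Then, with $\psi=\psi_n$ in $Q_J$ and as $n\to\infty$,
\begin{equation}\label{id}
0\le\frac1n\,\E\Big[\one_F\sum_{J\in\cJ_n,\ t_J<\tau}Q_J\Big]=\int\phi\;\Theta[\psi_n,p_n,q_n]\,d\bm+o(1).
\end{equation}
\end{proposition}

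\begin{proof}
Let $\tau'=\tau\wedge t''$ and let $\rho_\ep$ be a mollifier on $\R^N$. For $J\in\cJ_n$ with $t_J<\tau$ and for $s\in J'$, we use \eqref{K2} on $(t_J,s\wedge\tau']$ with
\[
\Phi_r=\varphi_r(x,\xi)\,\psi_n(\xi,\zeta)\,\rho_\ep\big(y-x-b\,(W_s-W_r)\big),\qquad\varphi_r(x,\xi)=\varphi\big(x-a(\xi)(W_r-W_{t_J})\big).
\]
This function has the required form. It depends on the future of the path, which is allowed because \eqref{K2} holds path by path for all $\Phi$. We multiply by $G_J\one_F\one_{\{t_J<\tau\}}$, average over $s\in J'$, take expectations and let $\ep\to0$. Where $G_J\ne0$, only points of $\cB_R$ are involved if $n$ is large and $\ep$ is small.

\emph{The initial time.} By \eqref{law}, the term at $r=t_J$ tends to $\E[\one_F\one_{\{t_J<\tau\}}Q_J]$.

\emph{The final time.} If $s\le\tau'$, the term at $r=s$ tends to zero, because
\[
\bar f(x,\xi,s)f(x,\zeta,s)=0\quad\text{for}\quad\xi<\zeta .
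\]
The case $t_J<\tau'<s$ occurs for at most three windows of each generation. For $\xi<\zeta$ we have $\bar f(x,\xi)f(x+z,\zeta)\le|f(x+z,\zeta)-f(x,\zeta)|$. So each of these windows contributes at most
\[
C\int_{-U}^U\sup_{|z|\le C\ell_n}\|f(\cdot+z,\zeta,\tau')-f(\cdot,\zeta,\tau')\|_{L^1(\cB_R)}\,d\zeta,
\]
which is bounded and tends to zero as $n\to\infty$.

\emph{The measure terms.} Here the future enters only through $G_J$ and $W_s-W_r$. By \eqref{proj} and \eqref{law}, the factor $\rho_\ep(y-x-b(W_s-W_r))$ is replaced by $(\rho_\ep*K^J)(y-x)$, where $K^J=\kappa^J_r(b^{-1}\cdot)/|\det b|$. By \eqref{up} and the analogue of \eqref{dK},
\begin{equation}\label{L1}
\|K^J\|_{L^1_z}+\|\partial_\xi K^J\|_{L^1_z}+\|\partial_\zeta K^J\|_{L^1_z}\le C\sum_i|b_i|^{-1}.
\end{equation}
We may thus let $\ep\to0$. After being moved to the side opposite to the initial term, the measure terms become the expectation of $\one_F$ times
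\[
-\int\!\!\int\partial_\xi(\varphi_r\psi_nK^J)\,f(x+z,\zeta,r)\,dz\,d\zeta\,dm(x,\xi,r)
+\int\!\!\int\varphi_r(y-z,\xi)\,\partial_\zeta(\psi_nK^J)\,\bar f(y-z,\xi,r)\,dz\,d\xi\,dm(y,\zeta,r),
\]
where $r$ runs over $(t_J,t'']$. On the support of the integrands, $|z|$ and $|W_r-W_{t_J}|$ are at most $C\ell_n$. Hence $\partial_\xi\varphi_r$, $\varphi_r(x,\xi)-\varphi(x)$ and $\varphi_r(y-z,\xi)-\varphi(y)$ are $O(\ell_n)$. By \eqref{L1} and the assumption on $\psi_n$, replacing $\varphi_r$ by $\varphi$ costs at most $Cn\ell_n$ times the expected mass of $|m|$ over $J$.

Summing over $J\in\cJ_n$ and dividing by $n$ gives \eqref{id}, since $n\ell_n\to0$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{sec:proof}

We need two deterministic lemmas. In the first, the main hypothesis is the weak form of the inequality $p\,\mu'(\xi)\ge q\,\mu'(\zeta)$ for $\xi<\zeta$. It forces $\mu$ to increase first and to decrease afterwards.

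\begin{lemma}\label{real}
Let $\mu$ be a compactly supported signed measure on $\R$. Let $g:\R\to[0,1]$ be nonincreasing, equal to $1$ near $-\infty$ and to $0$ near $+\infty$. Assume that for every $\ep>0$ there are $p,q\ge0$ on $\cO$ such that

(a) on each compact subset of $\cO$ the functions $p,p_\xi,p_{\xi\xi},q,q_\zeta,q_{\zeta\zeta}$ are bounded and, for some $c,C>0$,
\[
c\,(g(\zeta)-\ep)\le p\le Cg(\zeta)\quad\text{and}\quad c\,(1-g(\xi)-\ep)\le q\le C(1-g(\xi));
\]

(b) $\int\Theta[\psi,p,q]\,d\mu\ge0$ for all $0\le\psi\in C^1_c(\cO)$.

Then $\mu^-$ is concentrated on at most one point.
\end{lemma}

\begin{proof}
Let $u_-=\sup\{g=1\}$ and $u_+=\inf\{g=0\}$, so that $u_-\le u_+$. Given $\xi_0<u_+$, choose $\zeta_0\in(\xi_0,u_+)$ with $(\xi_0,\zeta_0)\in\cO$, and a smooth $\psi_2\ge0$ of integral one supported near $\zeta_0$. If $\ep$ is small, $\bar p(\xi)=\int\psi_2(\zeta)p(\xi,\zeta)\,d\zeta$ is positive and of class $C^1$ near $\xi_0$. For $\psi_1\ge0$ supported near $\xi_0$, the choice $\psi=\psi_1(\xi)\psi_2(\zeta)/\bar p(\xi)$ in (b) gives
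\[
-\int\psi_1'\,d\mu\ge-\int\frac{\psi_1(\xi)}{\bar p(\xi)}\Big(\int\partial_\zeta(\psi_2q)(\xi,\zeta)\,d\mu(\zeta)\Big)d\xi .
\]
The inner integral is bounded. It vanishes for $\xi<u_-$, since $q=0$ there. Thus the distribution $\mu'$ is locally bounded below on $(-\infty,u_+)$ and nonnegative on $(-\infty,u_-)$. In the same way, $\mu'$ is locally bounded above on $(u_-,\infty)$ and nonpositive on $(u_+,\infty)$. As $\mu$ has compact support, $\mu\ge0$ outside $[u_-,u_+]$. This settles the case $u_-=u_+$.

If $u_-<u_+$, then $\mu$ is a function of bounded variation, locally Lipschitz in $(u_-,u_+)$. It can only jump up at $u_-$ and down at $u_+$, so its limits from inside at both points are nonnegative. Suppose that $\mu(\xi_*)<0$ at an interior point. Then $\mu'<0$ on a subset of $(u_-,\xi_*)$ of positive measure, and $\mu'>0$ on a subset of $(\xi_*,u_+)$ of positive measure. But (b) says that $p\,\mu'(\xi)\ge q\,\mu'(\zeta)$ for almost all $u_-<\xi<\zeta<u_+$, and $p>0$ where $g(\zeta)>\ep$. For small $\ep$ this is a contradiction.
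\end{proof}

The second lemma is a Lipschitz approximation of Lusin type, obtained from McShane's formula.

\begin{lemma}\label{lip}
Let $I$ be a compact interval, $\hat u:\R^N\to I$ measurable and $\Lambda>0$. Let $\rho(x)$ be the supremum of the $r>0$ such that $|\hat u(y)-\hat u(x)|>r$ on a proportion at least $2^{-N-1}$ of $\cB(x,\Lambda r)$, with $\rho(x)=0$ if there is no such $r$. Then there is $v:\R^N\to I$ with Lipschitz constant $2/\Lambda$ and $|\hat u-v|\le2\rho$.
\end{lemma}

\begin{proof}
If $r>\max(\rho(x),\rho(x'),|x-x'|/\Lambda)$, the balls $\cB(x,\Lambda r)$ and $\cB(x',\Lambda r)$ have a proportion at least $2^{-N}$ in common. They therefore contain a point at which $\hat u$ is within $r$ of both $\hat u(x)$ and $\hat u(x')$. Hence
\[
|\hat u(x)-\hat u(x')|\le2\rho(x)+2\rho(x')+2|x-x'|/\Lambda .
\]
It suffices to take $v(x)=\inf_{x'}[\hat u(x')+2\rho(x')+2|x-x'|/\Lambda]$, truncated to $I$.
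\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show first that $\mu_e^-$ is at most a single atom, then that it has no atom outside $\Sigma$, and we conclude.

\medskip
{\bf Step 1. For $\lambda$-almost every $e$, the measure $\mu_e^-$ is concentrated on at most one point.}

We take $L=1$, an integer $M$, and a test function $\psi_n=\psi$ which is smooth and independent of $n$. In this step we let the sum defining $\kappa^n$ run over all windows of generations $n<k\le2n$ with $t_J\ge0$, so that $p_n$ and $q_n$ do not depend on $\phi$.

On a compact subset of $\cO$, \eqref{upn} and two differentiations as in \eqref{dK} show that $K_n$ and its first two derivatives in $(\xi,\zeta)$ are bounded by
\begin{equation}\label{env}
\frac C{n|z|^N}\min\big(1,(|z|/\ell_{2n})^{1/2}\big)\one_{\{|z|\le C\ell_n\}} .
\end{equation}
The integral of \eqref{env} is bounded in $n$. Hence $p_n$ with two $\xi$-derivatives, $q_n$ with two $\zeta$-derivatives, and $\Theta[\psi,p_n,q_n]$ are uniformly bounded. Enlarging the sum changes $\kappa^n_t$ on $(t',t'')$ only for $t\le t'+3h_n$, and the mass of $|\bm|$ over these times tends to zero. So \eqref{id} gives
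\begin{equation}\label{liminf}
\liminf_{n\to\infty}\int\phi\;\Theta[\psi,p_n,q_n]\,d\bm\ge0 .
\end{equation}

We compare $p_n$ and $q_n$ with
\[
g_n(e,\zeta)=\frac1n\sum_{n<k\le2n}\frac1{|\cB(x,\ell_k)|}\int_{\cB(x,\ell_k)}f(y,\zeta,t)\,dy .
\]
The kernel of this average is at least $c/(n|z|^N)$ on $\ell_{2n}\le|z|<\ell_{n+1}$. Outside this annulus, \eqref{env} has integral $O(1/n)$. Thus $p_n\le Cg_n(e,\zeta)+C/n$.

For a lower bound, let $J_k$ be the window of generation $k$ with $t\in(t_J,t_J+h_k]$, and let $\pi_k=\E_t\one_{\{X_{J_k}\le M\}}$. By \eqref{low}, $K^{J_k}\ge c\,\pi_k\ell_k^{-N}$ on $\cB(0,\ell_{k+j})$, where $j$ depends only on the compact set. Shifting $k$ by $j$ changes $g_n$ by at most $j/n$. By the definition of $\Omega_n$,
\[
\frac1n\sum_k(1-\pi_k)\le\frac{M_0}M+\E_t\one_{\Omega_n^c}.
\]
Therefore
\[
c\Big(g_n(e,\zeta)-\frac{M_0}M-\frac jn-\E_t\one_{\Omega_n^c}\Big)\le p_n\le Cg_n(e,\zeta)+\frac Cn .
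\]
The same bounds hold for $q_n$ with $1-g_n(e,\xi)$ in place of $g_n(e,\zeta)$. By \eqref{proj} and Lemma \ref{scales}, $\E_t\one_{\Omega_n^c}\to0$ in $L^1(\lambda)$.

Along a subsequence, $g_n$ and, for every $M$, the pairs $(p_n,q_n)$ converge weakly in $L^2(\lambda;L^2_{\rm loc})$ to limits $g$ and $(p,q)$. Fix $M$. By Mazur's lemma, convex combinations of later and later terms converge in $L^2_{\rm loc}$ for almost every $e$. So $g,p,q$ satisfy (a) of Lemma \ref{real} with $\ep=M_0/M$. Because of the bounds on the second derivatives, the corresponding functions $\Theta$ converge boundedly and, for almost every $e$, uniformly in $\xi$. Hence \eqref{liminf} gives $\int\phi\,\Theta[\psi,p,q]\,d\bm\ge0$.

Letting $\phi$ vary, and then $\psi$ in a countable dense set, we obtain (b) for $\mu=\mu_e$ and almost every $e$. Since $M$ is arbitrary, Lemma \ref{real} applies.

\medskip
{\bf Step 2. For $\lambda$-almost every $e$, the measure $\mu_e^-$ has no atom outside $\Sigma$.}

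Let $I^*$ be a compact interval disjoint from $\Sigma$, and let $c_0>0$ be a lower bound for all the $|a_i'|$ on $I^*$. Let $I_j=[\xi_0-jd,\xi_0+jd]$, where $I_{12}\subset I^*$. We claim that, for almost every $e$,
\begin{equation}\label{claim}
\mu_e^-(I_1)\le C\,\mathcal R(e),\qquad\mathcal R(e)=\mu_e^+(I_{12})+d\,|\mu_e|(I_{12})+|\mu_e|(I_{12}\setminus I_1).
\end{equation}
In this step $C$ is independent of $\xi_0$, $d$, $\phi$ and $n$, while $C'$ may depend on $\xi_0$, $d$ and $\phi$.

We take $M=2M_0$. By \eqref{GRR} there is $C_1$ such that $\operatorname{osc}_JW\le C_1\ell$ when $X_J\le M$. We set $\Lambda_0=4C_1\max_{I^*}|a'|$ and $L=\max(1,2\Lambda_0/c_0)$. With $c_n=4^{-n}$, let
\[
\psi_n(\xi,\zeta)=\tilde\theta(\xi)\,\chi_n(\zeta-\xi).
\]
Both factors are smooth with values in $[0,1]$. The first equals $1$ on $I_6$, is supported in $I_7$ and has $|\tilde\theta'|\le2/d$. The second equals $1$ on $[2c_n,4d]$, is supported in $[c_n,5d]$ and has total variation $2$. On $I^*\times I^*$ we have $c_0|\zeta-\xi|\le|b_i|\le C|\zeta-\xi|$, so Proposition \ref{two} applies.

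\smallskip
\emph{An upper bound for the number of pairs.} Let $\partial=\partial_\xi+\partial_\zeta$. The point of this choice is that $|\partial b_i|=|a_i'(\xi)-a_i'(\zeta)|\le C|b_i|$. By \eqref{upn} and \eqref{dK}, on the support of $\psi_n$,
\[
K_n+|\partial K_n|\le\Gamma_n(z):=\frac C{n|z|^N}\min\Big(1,\Big(\frac{|z|}{c_n\ell_{2n}}\Big)^{1/2}\Big)\one_{\{|z|\le C\ell_n\}},\qquad\int\Gamma_n\,dz\le C .
\]
In the definition of $\Theta$ we write $\partial_1=\partial-\partial_2$ and $\partial_2=\partial-\partial_1$, and we use that $f$ and $\bar f$ are indicators of half-lines. Omitting $t$, we find
\begin{align*}
\Theta[\psi_n,p_n,q_n](\xi)={}&\int\big[(\psi_nK_n)(z,\xi,u(x+z))+(\psi_nK_n)(z,u(x-z),\xi)\big]\,dz\\
&+\iint\big[\partial(\psi_nK_n)(z,\zeta,\xi)\,\bar f(x-z,\zeta)-\partial(\psi_nK_n)(z,\xi,\zeta)\,f(x+z,\zeta)\big]\,d\zeta\,dz .
\end{align*}
Both lines vanish for $\xi\notin I_{12}$. The first lies between $0$ and $C$. In the second, $|\zeta-\xi|\le5d$ and $\partial\psi_n=\tilde\theta'\chi_n$, which vanishes when $\xi\in I_1$. So the second line is bounded by $Cd$ on $I_1$ and by $C$ elsewhere. The first line contributes with the good sign on $\bm^-$, and \eqref{id} yields
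\begin{equation}\label{upper}
\limsup_{n\to\infty}\frac1n\,\E\Big[\one_F\sum_{J\in\cJ_n,\ t_J<\tau}Q_J\Big]\le C\int\phi\,\mathcal R\,d\lambda .
\end{equation}
Let $\tilde Q_J[\varphi]$ be defined like $Q_J$, with $\ell^{-N}\one_{\{|w|\le L\ell\}}$ in place of $\kappa^J_{t_J}$. It is $\cF_{t_J}$-measurable. By \eqref{low}, the bound \eqref{upper} remains true with $\one_{\{X_J\le M\}}\tilde Q_J[\varphi]$ in place of $Q_J$.

\smallskip
\emph{Few pairs imply that $u$ is almost Lipschitz.} Fix $J\in\cJ_n$ with $t'<t_J<\tau$ and $X_J\le M$. We have $\tilde Q_J[\varphi]=\iint\varphi(x)\mathcal N(x,y)\,dx\,dy$, where
\[
\mathcal N(x,y)=\iint\psi_n(\xi,\zeta)\,\frac{\one_{\{|b^{-1}(y-x)|\le L\ell\}}}{\ell^N|\det b|}\,\bar f(x,\xi,t_J)\,f(y,\zeta,t_J)\,d\xi\,d\zeta .
\]
We apply Lemma \ref{lip} with $\Lambda=\Lambda_0\ell$ to the truncation $\hat u$ of $u(\cdot,t_J)$ to $I_2$.

Suppose that $r\ge4c_n$, $|y-x|<\Lambda r$ and $|\hat u(y)-\hat u(x)|>r$. The pairs $(\xi,\zeta)$ which lie between these two values and satisfy $r/2<\zeta-\xi<3r/4$ fill an area at least $r^2/16$. For them $\psi_n=1$, $|b^{-1}(y-x)|\le L\ell$ and $|\det b|\le Cr^N$. Hence $\mathcal N(x,y)+\mathcal N(y,x)\ge c\,r^2(\ell r)^{-N}$. Integrating in $y$ and recalling the definition of $\rho$, we get
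\[
\rho(x)^2\le16c_n^2+C\int\big(\mathcal N(x,y)+\mathcal N(y,x)\big)\,dy .
\]
Fix $0\le\tilde\varphi\in C^1_c(\cB_R)$ equal to $1$ near the support of $\varphi$. Where $\mathcal N(y,x)\ne0$ we have $|x-y|\le C\ell$, and so $\varphi(x)\le\varphi(y)+C'\ell\tilde\varphi(y)$ for large $n$. We mollify the function given by Lemma \ref{lip}, changing it by at most $c_n$. This produces a smooth $v:\R^N\to I_2$ such that
\begin{equation}\label{approx}
|Dv|\le\frac2{\Lambda_0\ell}\quad\text{and}\quad\int\varphi\,|\hat u-v|^2\,dx\le C\,\tilde Q_J[\varphi]+C'\ell\,\tilde Q_J[\tilde\varphi]+C'c_n^2 .
\end{equation}

\smallskip
\emph{The relative entropy.} Let $0\le\theta\le1$ be smooth, equal to $1$ on $I_1$ and supported in $I_2$, with $|\theta'|\le2/d$. Set
\[
\Phi(x,\xi)=\varphi(x)\theta(\xi)(\xi-v(x)),\qquad x_r=x-a(\xi)(W_r-W_{t_J}),
\]
and
\[
\mathcal E(r)=\iint\Phi(x_r,\xi)\big(f(x,\xi,r)-\one_{\{\xi<v(x_r)\}}\big)\,dx\,d\xi .
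\]
The two factors in the integrand have the same sign, so $\mathcal E\ge0$. Also $\mathcal E(t_J)\le\frac12\int\varphi|\hat u-v|^2dx$. The term containing the indicator does not depend on $r$. Hence \eqref{K} on $J^0$ gives
\[
-\int_{J^0}\partial_\xi\big[\Phi(x_r,\xi)\big]\,dm\le\frac12\int\varphi\,|\hat u-v|^2\,dx .
\]
Up to an error bounded by $C'\ell$, the integrand on the left equals
\[
\varphi(x)\theta(\xi)\big(1+Dv(x_r)\cdot a'(\xi)(W_r-W_{t_J})\big)+\varphi(x)\theta'(\xi)(\xi-v(x_r)).
\]
By the choice of $\Lambda_0$, the first bracket lies in $[1/2,3/2]$. Moreover $|\theta'(\xi)(\xi-v)|\le8\cdot\one_{I_2\setminus I_1}(\xi)$. Using \eqref{approx}, we obtain
\begin{align*}
\int_{J^0}\varphi\,\one_{I_1}\,dm^-\le{}&C\,\tilde Q_J[\varphi]+C\int_{J^0}\varphi\,\big(\one_{I_2}\,dm^++\one_{I_2\setminus I_1}\,d|m|\big)\\
&+C'\Big(\ell\,\tilde Q_J[\tilde\varphi]+\ell\int_{J^0}d|m|+c_n^2\Big).
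\end{align*}

\smallskip
\emph{The average over the scales.} We sum this inequality over the $J\in\cJ_n$ with $t'<t_J<\tau$ and $X_J\le M$, multiply by $\one_F/n$ and take expectations. The intervals $J^0$ of one generation are disjoint and contained in $(t',t'']$. There are at most $C4^n$ of them, and $4^nc_n^2\to0$. By \eqref{upper}, used for $\varphi$ and for $\tilde\varphi$, the upper limit of the right hand side is at most $C\int\phi\,\mathcal R\,d\lambda$.

On $\Omega_n$, since $M=2M_0$, every $t\in(t',\tau\wedge t''-h_n)$ belongs to one of the retained intervals $J^0$ for at least half of the generations. So the lower limit of the left hand side is at least $\frac12\int\phi\,\mu_e^-(I_1)\,d\lambda$. As $\phi$ is arbitrary, \eqref{claim} follows.

For almost every $e$, the bound \eqref{claim} holds for all rational $\xi_0$ and $d$ at once. Given $\xi_*$ in the interior of $I^*$, let $d\to0$ with $\xi_*\in I_1$. We find $\mu_e^-(\{\xi_*\})\le C\mu_e^+(\{\xi_*\})$, and hence $\mu_e^-(\{\xi_*\})=0$, because $\mu_e^+$ and $\mu_e^-$ are mutually singular. The interiors of countably many intervals $I^*$ cover $\R\setminus\Sigma$, and Step 2 is complete.

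\medskip
{\bf Step 3. Conclusion.}

By Steps 1 and 2, $\mu_e^-$ is concentrated on $\Sigma$ for almost every $e$. By Proposition \ref{basic}(i), $|m|$ does not charge $\{\xi\in\Sigma\}$. Hence $m^-=0$ almost surely on $\cB_R\times\R\times(0,\tau]$. Letting $U\to\infty$ and then $R\to\infty$ ends the proof.
\end{proof}

\section{The role of the assumptions}\label{sec:ex}

We finish with three examples and a question.

The noise is needed. Let $N=1$, $A(u)=u^2/2$ and $W_t=t$. The stationary rarefaction shock $u=\operatorname{sgn}x$ is a quasi-solution, with the negative measure
\[
m=\tfrac12(\xi^2-1)\one_{\{|\xi|<1\}}\,\delta_0(dx)\,d\xi\,dt .
\]

The finiteness of $m$ is needed. Since $A(u)$ is constant for the same function $u$, it solves \eqref{scl} in the sense of distributions for every path, and it is adapted. Its defect is given by the formula above with $dW$ in place of $dt$, which is not a measure when $W$ has infinite variation.

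Adaptedness is needed, for every flux and path in Theorem \ref{main}. Let $\tilde u$ be the entropy solution with path $\tilde W_t=W_{T-t}-W_T$ and initial datum $\one_{[0,1]^N}$, and let $\tilde m$ be its measure. Then $\tilde m\ne0$. Otherwise, for $0<\xi<1$, the sets $\{\tilde u(\cdot,t)>\xi\}$ would be the cubes $[0,1]^N+a(\xi)\tilde W_t$, which by \eqref{nd} are not nested when $\tilde W_t\ne0$. By \eqref{K}, $u(x,t)=\tilde u(x,T-t)$ is a quasi-solution for the path $W$, and its measure is the time reversal of $-\tilde m$. In particular Theorem \ref{main}, unlike the regularity results of \cite{CG}, cannot hold for all quasi-solutions of a fixed path.

Finally, the proof uses that the noise is nondegenerate in all $N$ directions. When $N\ge2$ and a single path drives all the components of the flux, the kernels $K^J$ are concentrated on lines which turn with $(\xi,\zeta)$, and \eqref{L1} fails. We do not know whether the conclusion of Theorem \ref{main} holds in that case.

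\begin{thebibliography}{99}\small

\bibitem{Br} Y. Brenier. Averaged multivalued solutions for scalar conservation laws. \emph{SIAM J. Numer. Anal.} 21 (1984), 1013--1037.

\bibitem{CG} K. Chouk and B. Gess. Path-by-path regularization by noise for scalar conservation laws. \emph{J. Funct. Anal.} 277 (2019), 1469--1498.

\bibitem{Da} C. M. Dafermos. The second law of thermodynamics and stability. \emph{Arch. Rational Mech. Anal.} 70 (1979), 167--179.

\bibitem{DOW} C. De Lellis, F. Otto and M. Westdickenberg. Structure of entropy solutions for multi-dimensional scalar conservation laws. \emph{Arch. Ration. Mech. Anal.} 170 (2003), 137--184.

\bibitem{DW} C. De Lellis and M. Westdickenberg. On the optimality of velocity averaging lemmas. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20 (2003), 1075--1085.

\bibitem{Di} R. J. DiPerna. Uniqueness of solutions to hyperbolic conservation laws. \emph{Indiana Univ. Math. J.} 28 (1979), 137--188.

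\bibitem{Fl} F. Flandoli. \emph{Random perturbation of PDEs and fluid dynamic models}. Lecture Notes in Math. 2015, Springer, 2011.

\bibitem{FGP} F. Flandoli, M. Gubinelli and E. Priola. Well-posedness of the transport equation by stochastic perturbation. \emph{Invent. Math.} 180 (2010), 1--53.

\bibitem{GG} P. Gassiat and B. Gess. Regularization by noise for stochastic Hamilton--Jacobi equations. \emph{Probab. Theory Related Fields} 173 (2019), 1063--1098.

\bibitem{GM} B. Gess and M. Maurelli. Well-posedness by noise for scalar conservation laws. \emph{Comm. Partial Differential Equations} 43 (2018), 1702--1736.

\bibitem{GS} B. Gess and P. E. Souganidis. Long-time behavior, invariant measures, and regularizing effects for stochastic scalar conservation laws. \emph{Comm. Pure Appl. Math.} 70 (2017), 1562--1597.

\bibitem{GP} F. Golse and B. Perthame. Optimal regularizing effect for scalar conservation laws. \emph{Rev. Mat. Iberoam.} 29 (2013), 1477--1504.

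\bibitem{LO} X. Lamy and F. Otto. On the regularity of weak solutions to Burgers' equation with finite entropy production. \emph{Calc. Var. Partial Differential Equations} 57 (2018); arXiv:1704.07633.

\bibitem{Le} M. Ledoux. \emph{The concentration of measure phenomenon}. Amer. Math. Soc., 2001.

\bibitem{LeF} P. G. LeFloch. \emph{Hyperbolic systems of conservation laws. The theory of classical and nonclassical shock waves}. Birkh\"auser, 2002.

\bibitem{LPS} P.-L. Lions, B. Perthame and P. E. Souganidis. Scalar conservation laws with rough (stochastic) fluxes. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013), 664--686; arXiv:1309.1931.

\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor. A kinetic formulation of multidimensional scalar conservation laws and related equations. \emph{J. Amer. Math. Soc.} 7 (1994), 169--191.

\bibitem{Mar} E. Marconi. The rectifiability of the entropy defect measure for Burgers equation. \emph{J. Funct. Anal.} 283 (2022); arXiv:2004.09932.

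\bibitem{Pe} R. Peyre. Fractional Brownian motion satisfies two-way crossing. \emph{Bernoulli} 23 (2017), 3571--3597; arXiv:1508.00553.

\end{thebibliography}
\end{document}
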